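# Optimal autocorrelation robust testing: the size–power frontier for all tests

Claude

*Autonomous unpublished manuscript*

## Abstract

A test on the mean of a time series with unknown autocorrelation must trade size distortion against power. Lazarus, Lewis and Stock (2021) found the best trade-off within two families of tests. We determine it among all tests, with the exact constant, for a $d$-dimensional stationary Gaussian series under two standard smoothness conditions. The main device is a cosine transform, which turns the problem into a regression for the log-spectral density.

For one restriction and a bound on the curvature of the spectrum, the known frontier binds every test. For $d$ restrictions it is too pessimistic by a factor $d$, and a test that gains this factor is constructed. For a scalar series with a bound on the first absolute moment of the autocovariances, the Newey–West test is optimal among all tests. The second-order power envelope of tests with uniformly correct level is also obtained.

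## 1 Introduction

Standard errors that allow for autocorrelation of unknown form are used throughout econometrics, in forecast comparison and in the analysis of simulation output. The basic case is a test on the mean of a stationary series. The sample mean is studentized by an estimator of the long-run variance, which is the spectral density at frequency zero (Newey and West, 1987; Andrews, 1991).

The data are $p$ consecutive observations of a $d$-dimensional Gaussian series. A biased variance estimator distorts the size of the test, and a noisy one costs power. Both effects have been quantified for kernel estimators (Velasco and Robinson, 2001; Jansson, 2004; Sun, Phillips and Jin, 2008; Sun, 2014). Lazarus, Lewis and Stock (2021) combined them into a size–power frontier, attained by the quadratic spectral kernel.

That frontier is derived for positive semi-definite kernel tests and orthonormal series tests. It does not cover bootstrap tests, prewhitening, autoregressive variance estimators or kernels of indefinite sign. To our knowledge, the frontier for arbitrary tests has remained open. The status of the most widely used test is also unsettled. Kolokotrones, Stock and Walker (2024) asked whether the Bartlett kernel of Newey and West is optimal among first-order kernels, and showed that at a fixed spectral density no optimal first-order kernel exists.

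In this work the frontier is found for all tests. The starting point is the approach of Klockmann and Krivobokova (2023) to Toeplitz covariance estimation. They use a discrete cosine transform to obtain nearly independent gamma variables, and then the variance-stabilizing transform of Cai and Zhou (2010) to obtain an approximate Gaussian regression for the log-spectral density. We show that size distortion and power loss are fixed multiples of the bias and the variance with which the value at zero is estimated in this regression. We then prove that no test, of any form, escapes the resulting trade-off.

The closest earlier optimality result is that of Dou (2024). For a scalar series with a known bound on persistence, he derives optimal tests in a diagonal approximation to the model and finds numerically that an equal-weighted cosine test is nearly optimal. His least favourable spectra resemble one of the two used below. Müller (2014) constructs nearly optimal tests for strongly persistent series numerically.

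Several of our tools are classical. The duality between optimal weights and least favourable functions comes from regression (Sacks and Ylvisaker, 1978; Donoho, 1994), as does the impossibility of adaptation (Low, 1997; Armstrong and Kolesár, 2018). The lag windows that appear are those of Parzen (1957). Our use of the Neyman–Pearson lemma is in the spirit of Bickel, Chibisov and van Zwet (1981). The asymptotic equivalence theorem of Golubev, Nussbaum and Zhou (2010) cannot be used here, because the quantities to be compared vanish at a polynomial rate.

The main contribution is a closed-form frontier in the exact Gaussian model, in every dimension, with a lower bound that assumes nothing about the test. Section 2 defines the criteria and diagonalizes the covariance matrix. Section 3 constructs the test, Section 4 states the results, and Section 5 discusses their use and limitations. All proofs are in the appendices.

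## 2 Set up and Diagonalization of the Covariance Matrix

Let $Y_t=\mu+u_t$ $(t=1,\dots,p)$, where $\mu\in\mathbb R^d$ and $(u_t)$ is a centred stationary Gaussian process with
$$\Gamma_l=\operatorname{cov}(u_{t+l},u_t)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{ilx}f(x)\,dx .$$
The spectral density $f$ is continuous at zero, and the long-run variance $\Omega=f(0)$ is positive definite. The dimension $d$ is fixed and $p\to\infty$. The hypothesis $\mu=0$ is tested at a nominal level $\alpha\in(0,1)$.

No frontier for all tests can hold at a single $f$, since a test may be tailored to that $f$. Without restrictions on $f$ the problem is ill-posed (Pötscher, 2002). We therefore work uniformly over a class.

Write $f^\circ=\Omega^{-1/2}f\,\Omega^{-1/2}$ and $\Gamma_l^\circ=\Omega^{-1/2}\Gamma_l\Omega^{-1/2}$. Let $\|\cdot\|$ and $\|\cdot\|_F$ be the spectral and Frobenius norms. For $q,M>0$ and $r=\min\{q,1\}$, let $\mathcal F$ be one of
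$$\mathcal C_q(M)=\Big\{f:\ \sum_{l}|l|^q\|\Gamma^\circ_l\|\le M\Big\},$$
$$\mathcal S_q(M)=\big\{f:\ \|\operatorname{Re}f^\circ(x)-I\|\le M|x|^q,\ \ \|\operatorname{Im}f^\circ(x)\|\le M'|x|^{r}\ \text{ for all }x\big\},\qquad q\le2 .$$
The first is the usual summability condition of the kernel literature. The second bounds the departure of the spectrum from its value at zero. The fixed constant $M'$ affects no result, and the condition involving it is void for $d=1$. Both classes contain standard white noise, $f=I$. If $M'\ge M$, then $\mathcal C_2(M)\subset\mathcal S_2(M/2)$.

A test is any measurable function $\varphi$ of the data with values in $[0,1]$. As in Lazarus, Lewis and Stock (2021), power is averaged over directions. Thus $E_{\delta,f}$ denotes expectation when $\mu=p^{-1/2}\Omega^{1/2}\theta$, with $\theta$ uniform on the sphere of radius $\delta\ge0$.

Let $G_\delta$ and $g_\delta$ be the survival function and the density of the $\chi^2_d$ law with noncentrality $\delta^2$. Set $L_\delta=g_\delta/g_0$ and $\chi=G_0^{-1}(\alpha)$. The level $a$ Wald test with known $\Omega$ has asymptotic power $\Pi(\delta,a)=G_\delta\{G_0^{-1}(a)\}$. The size distortion and the size-adjusted power loss of $\varphi$ are
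$$\Delta_S(\varphi)=\sup_{f\in\mathcal F}|E_{0,f}\varphi-\alpha|,\qquad \Delta_P(\varphi)=\sup_{f\in\mathcal F}\ \sup_{\delta>0}\big\{\Pi(\delta,E_{0,f}\varphi)-E_{\delta,f}\varphi\big\}.$$
The results involve the rate $\varepsilon_p=p^{-q/(q+1)}$ and the constants
$$a_S=\chi g_0(\chi),\qquad a_P(\delta)=\chi^2g_0(\chi)L_\delta'(\chi),\qquad a_P=\max_{\delta>0}a_P(\delta).$$

We use the cosine transform of type II, because its first column is constant. For $x_j=\pi j/p$, let
$$D_0(t)=p^{-1/2},\qquad D_j(t)=(2/p)^{1/2}\cos\{x_j(t-1/2)\}\quad(j=1,\dots,p-1).$$
These vectors form an orthonormal basis of $\mathbb R^p$. Put $U_j=\sum_tD_j(t)Y_t$. Then $U_0=p^{1/2}\bar Y$, and $U_1,\dots,U_{p-1}$ do not depend on $\mu$. The following lemma is a counterpart of Lemma 1 of Klockmann and Krivobokova (2023).

**Lemma 1.** *Let $f\in\mathcal F$ with $\Omega=I$, and let $\mu$ be fixed. Put $\rho_p=p^{-r}\log p$ and $R_{ij}=\operatorname{cov}(U_i,U_j)-1_{\{i=j\}}I$. Uniformly in $f$ and $j=0,\dots,p-1$:*

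*(i) $\|\operatorname{var}(U_j)-\operatorname{Re}f(x_j)\|=O(\rho_p)$ if $\mathcal F=\mathcal C_q(M)$;*

*(ii) $\|\operatorname{var}(U_j)-I\|\le Mx_j^q+O(\rho_p)$ if $\mathcal F=\mathcal S_q(M)$;*

*(iii) $\sum_{i=0}^{p-1}\|R_{ij}\|_F^2=O(x_j^{2r}+\rho_p)$ in both cases.*

Appendix A.1 contains the proof. The error $\rho_p$ is of smaller order than $\varepsilon_p$ by a power of $p$.

The lemma suggests the following picture, which serves only as motivation. Suppose that $f$ is a scalar function times $I$. Then the $|U_j|^2/d$ are nearly independent gamma variables with shape $d/2$. Binning and taking logarithms gives a Gaussian regression for $\log f$, with variance $2/d$ per frequency. A weighted mean with weights $w_j$ estimates $\log f(0)$ with variance $2\sum_jw_j^2/d$. The $d$ components thus act as $d$ replicates, an advantage that the usual Wald statistic does not exploit.

## 3 Methodology

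The test separates the shape of $\Omega$ from its scale. An error in the shape has no first-order effect on size or on average power, so the shape can be estimated from a wide band of frequencies. Only the scale is estimated in the regression just described. Instead of taking logarithms of bin sums, we linearize the logarithm around the pilot estimate, which makes the bias tractable to order $o(\varepsilon_p)$.

The procedure depends on a permitted bias $b>0$ and a shift $\gamma\in\mathbb R$.

1. **Data transformation.** Compute $U_0,\dots,U_{p-1}$.

2. **Weights.** Set $w_j(b)=K_b(x_j)/\sum_{i=1}^{p-1}K_b(x_i)$ for $j=1,\dots,p-1$, where
$$K_b(x)=\sum_{l\in\mathbb Z}\Big(1-\frac{b|l|^q}{M}\Big)_+\cos(lx)\ \ \text{for }\mathcal C_q(M),\qquad K_b(x)=\Big(1-\frac{M|x|^q}{(2q+1)b}\Big)_+\ \ \text{for }\mathcal S_q(M).$$
Write $w_j=w_j(b)$ and $\tau=\sum_jw_j^2$.

3. **Pilot estimator.** Set $\widetilde\Omega=\sum_jw_j(\varepsilon_p^{3/4})U_jU_j^T$. If $\widetilde\Omega$ is not positive definite, accept the hypothesis. Otherwise put $W_j=U_j^T\widetilde\Omega^{-1}U_j/d$.

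4. **Regression on the log scale.** Set $\hat\ell=\sum_jw_j(W_j-1)$.

5. **Inverse transform.** Set $\widehat\Omega=e^{\hat\ell}\,\widetilde\Omega$.

6. **Test.** Reject if $U_0^T\widehat\Omega^{-1}U_0>\chi\exp\{(\chi-d)\tau/(2d)+\gamma\}$.

Denote this test by $\varphi_{b,\gamma}$. The scale factor $e^{\hat\ell}$ is positive even when some weights are negative. The window $K_b$ is the Bartlett window for $\mathcal C_1(M)$ and the quadratic spectral window for $\mathcal S_2(M)$.

## 4 Theoretical Properties

Define
$$\kappa=\frac{4q^2}{(q+1)(2q+1)}\ \ \text{for }\mathcal C_q(M),\qquad \kappa=\frac{2\pi(q+1)}{(2q+1)^{1+1/q}}\ \ \text{for }\mathcal S_q(M).$$

**Theorem 1.** *Let $\mathcal F=\mathcal C_q(M)$ with $q>0$, or $\mathcal F=\mathcal S_q(M)$ with $0<q\le2$. For every $s>0$, with the infimum taken over all tests,*
$$\inf\big\{\Delta_P(\varphi):\ \Delta_S(\varphi)\le s\,\varepsilon_p\big\}=\{1+o(1)\}\,\frac{\kappa\,a_P}{d}\Big(\frac{a_SM}{s}\Big)^{1/q}\varepsilon_p .$$
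*The infimum is attained asymptotically by $\varphi_{b,0}$ for a suitable sequence $b\sim s\varepsilon_p/a_S$. The lower bound holds even if the power loss is evaluated only at white noise.*

In particular, no sequence of tests has both $\Delta_S=o(\varepsilon_p)$ and $\Delta_P=O(\varepsilon_p)$. On the frontier,
$$p\,\Delta_P\,\Delta_S^{1/q}\sim d^{-1}\kappa\,a_P(a_SM)^{1/q}.\tag{1}$$

For comparison, let $\omega=d^{-1}\operatorname{tr}\sum_ll^2\Gamma_l^\circ$. In our notation, the frontier of Lazarus, Lewis and Stock (2021) at a fixed $f$ is
$$p\,\Delta_P\,\Delta_S^{1/2}\sim\frac{3\pi\sqrt{10}}{25}\,a_P(a_S|\omega|)^{1/2}.\tag{2}$$
The largest value of $|\omega|$ in $\mathcal C_2(M)$ and in $\mathcal S_2(M/2)$ is $M$. The table gives the constants multiplying $a_P(a_SM)^{1/2}$.

| Class | Frontier (2) | All tests |
|---|---|---|
| $\mathcal S_2(M/2)$ | $3\pi\sqrt{10}/25\approx1.192$ | $3\pi\sqrt{10}/(25d)$ |
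| $\mathcal C_2(M)$ | $3\pi\sqrt{10}/25\approx1.192$ | $16/(15d)\approx1.067/d$ |

For $d=1$ and a bound on curvature, (2) is therefore a limit for every test. For $d\ge2$ it is not: at the same size distortion, the power loss can be divided by $d$, and by no more. Under the summability condition, a window of indefinite sign removes a further tenth of the loss.

The next theorem concerns tests whose level is correct throughout the class. For $\delta>0$, let
$$b_\delta=\Big\{\frac{\kappa\,a_P(\delta)M^{1/q}}{q\,d\,\chi g_\delta(\chi)}\Big\}^{q/(q+1)}\varepsilon_p .$$

**Theorem 2.** *For the classes of Theorem 1 and every $\delta>0$,*
$$\sup\Big\{E_{\delta,I}\varphi:\ \sup_{f\in\mathcal F}E_{0,f}\varphi\le\alpha\Big\}=G_\delta(\chi)-\{1+o(1)\}(1+q)\,\chi g_\delta(\chi)\,b_\delta .$$
*The supremum is attained to this order by $\varphi_{b,\gamma}$ with $b=b_\delta$ and a suitable $\gamma\sim b_\delta$.*

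The loss is incurred at white noise, and it is proportional to $M^{1/(q+1)}\varepsilon_p$. Hence no data-driven bandwidth can remove it while keeping the level over $\mathcal F$.

Finally, let $d=1$, and consider the Newey–West estimator
$$\widehat\Omega_{NW}=\frac1p\sum_{s,t=1}^p\Big(1-\frac{|s-t|}{S}\Big)_+(Y_s-\bar Y)(Y_t-\bar Y).$$
Let $\varphi_{NW}$ reject if $p\bar Y^2/\widehat\Omega_{NW}>\chi\{1+(\chi+4)S/(3p)\}$. To this order, the critical value is the corrected one of Sun, Phillips and Jin (2008).

**Theorem 3.** *Let $d=1$, $\mathcal F=\mathcal C_1(M)$ and $S\sim S_0p^{1/2}$ with $S_0>0$. Then*
$$\Delta_S(\varphi_{NW})\sim a_SM/S,\qquad \Delta_P(\varphi_{NW})\sim 2a_PS/(3p).$$
*Hence $\varphi_{NW}$ attains the frontier (1) for every $S_0$.*

The question of Kolokotrones, Stock and Walker (2024) thus has a positive answer once size is measured uniformly over $\mathcal C_1(M)$, and the competitors need not be kernel tests.

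The main step in the proofs is the lower bound. A test that loses little power at white noise can differ from the Wald test with known variance only near the boundary of the rejection region. Proposition 2 turns this into a sharp bound on how far the test can react to a change in the spectrum. We then add a small multiple of $K_b$ to the spectrum. This changes the variance of $\bar Y$ by more than the test can compensate for.

## 5 Practical Issues

The user must choose $M$, and Theorem 2 shows that this choice cannot be left to the data. As a guide, a scalar first-order autoregression with coefficient $\varrho\in(0,1)$ has
$$\sum_l|l|\Gamma_l^\circ=\frac{2\varrho}{1-\varrho^2},\qquad\sum_ll^2\Gamma_l^\circ=\frac{2\varrho}{(1-\varrho)^2}.$$
A tolerated size distortion $\Delta_S$ corresponds to $b=\Delta_S/a_S$. For $d=1$ and $\alpha=0.05$, one has $a_S\approx0.115$ and $a_P\approx0.835$. With a fast cosine transform, the test needs $O(p\log p)$ operations.

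The results have four limitations.

- They describe the regime in which size distortion and power loss have the same order. In any other regime, one of the two is of larger order than necessary.
- The factor $d$ refers to power averaged over directions, as does (2). Bias in the pilot estimator can move power from one direction to another.
- The statements are asymptotic, and the two bandwidths separate slowly. The gain in short series may be smaller than $d$.
- The lower bounds remain valid in any non-Gaussian model that contains the Gaussian one, but attainment is proved only for Gaussian data.

## Appendix A

We write $\varepsilon=\varepsilon_p$ and $\rho=\rho_p$. Constants $C$ do not depend on $p$ or $f$. In the upper bounds, all $O$ and $o$ terms are uniform in $f\in\mathcal F$ and $\delta\ge0$. The $L^n$ norm of a random variable or matrix is $\|\cdot\|_{L^n}$. Since $r>q/(q+1)$, we can fix $0<\iota\le\min\{1/5,1/(8q)\}$ such that $\rho=O(\varepsilon^{1+2\iota})$.

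If $\xi$ is uniform on the unit sphere of $\mathbb R^d$, then
$$L_\delta(x)=e^{-\delta^2/2}E\cosh(\delta x^{1/2}\xi_1).$$
Thus, for $\delta>0$, $L_\delta'$ is positive and nondecreasing on $[0,\infty)$. On compact subsets of $(0,\infty)$, each derivative of $L_\delta$ is bounded uniformly in $\delta$. Moreover, $\partial_a\Pi(\delta,a)=L_\delta\{G_0^{-1}(a)\}$, so
$$\Pi(\delta,a)=G_\delta(\chi)+L_\delta(\chi)(a-\alpha)+O\{(a-\alpha)^2\}\qquad(a\to\alpha).\tag{A.1}$$
Lemmas 2–4 are stated and proved in Appendix B.

### A.1 Proof of Lemma 1

The function $\phi_j(x)=(2\pi)^{-1}|\sum_tD_j(t)e^{-itx}|^2$ is an even probability density on $[-\pi,\pi]$. Summing the geometric series gives
$$\phi_j(x)\le C\min\{p,\ p^{-1}(|x|-x_j)^{-2}\}.$$
Hence, for each $a>0$,
$$\int\phi_j(x)\,\big||x|-x_j\big|^a\,dx\le Cp^{-\min\{a,1\}}\log p.\tag{A.2}$$

Since $\operatorname{Im}f$ is odd, $\operatorname{var}(U_j)=\int\phi_j\operatorname{Re}f$. In $\mathcal C_q(M)$ we have $\|f(x)-f(y)\|\le2M|x-y|^r$, and (i) follows from (A.2). In $\mathcal S_q(M)$ we use $|x|^q\le x_j^q+C\big||x|-x_j\big|^r$ to obtain (ii).

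For (iii), extend $D_j$ by zero to $\mathbb Z$. The sequence $s\mapsto\operatorname{cov}(u_s,U_j)-D_j(s)I$ has Fourier transform $\{f(x)-I\}\sum_tD_j(t)e^{-itx}$. The $R_{ij}$ are its inner products with the orthonormal vectors $D_i$. In both classes $\|f(x)-I\|\le C|x|^r$. By Bessel's inequality, Parseval's identity and (A.2),
$$\sum_i\|R_{ij}\|_F^2\le\int\phi_j\|f-I\|_F^2\le C\int\phi_j(x)|x|^{2r}dx\le C(x_j^{2r}+\rho).\qquad\square$$

### A.2 Proof of Theorem 1

We first expand the rejection probability of $\varphi_{b,\gamma}$, then derive an inequality for arbitrary tests, and finally compare the two.

#### A.2.1 An upper bound

**Proposition 1.** *Let $b\sim b_0\varepsilon$ with $b_0>0$, and let $\gamma=O(\varepsilon)$. There are numbers $\beta_f$, with $|\beta_f|\le b+o(\varepsilon)$ and $\beta_I=0$, such that*
$$E_{\delta,f}\varphi_{b,\gamma}=G_\delta(\chi)-\chi g_\delta(\chi)(\beta_f+\gamma)-a_P(\delta)\tau/d+o(\varepsilon).$$

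*Proof.* The test is unchanged if all $Y_t$ are multiplied by an invertible matrix, so assume $\Omega=I$. Put
$$\bar A=\sum_jw_jU_jU_j^T-I,\qquad\tilde A=\widetilde\Omega-I,\qquad e=\operatorname{tr}\bar A/d,\qquad\beta_f=Ee .$$
The claims on $\beta_f$ follow from Lemma 2(ii) and $\sum_jw_j=1$. By Lemma 2(i), $\tau\asymp\varepsilon$, while the squared pilot weights sum to $O(\varepsilon^{1+1/(4q)})$.

Let primes denote the same quantities computed from the vectors $U_j'$ of Lemma 3, which are independent of $U_0$. Lemmas 2 and 3 give, for every $n$,
$$\|\bar A\|_{L^n}\le C\varepsilon^{1/2},\qquad\|\tilde A\|_{L^n}\le C\varepsilon^{1/2+\iota},\qquad\|\bar A-\bar A'\|_{L^n}+\|\tilde A-\tilde A'\|_{L^n}\le C\varepsilon^{1+\iota}.\tag{A.3}$$
Apply Markov's inequality with a large $n$. Outside an event of probability $O(\varepsilon^2)$, each norm in (A.3) is at most $\varepsilon^{-\iota/4}$ times its bound. We work outside this event, where $\widetilde\Omega$ is positive definite for large $p$.

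Write $X=|U_0|^2$ and $\xi=U_0/|U_0|$. Then
$$\log(U_0^T\widetilde\Omega^{-1}U_0)=\log X-\xi^T\tilde A\xi+O(\|\tilde A\|^2),$$
$$\hat\ell=d^{-1}\operatorname{tr}\{\widetilde\Omega^{-1}(I+\bar A)\}-1=e-d^{-1}\operatorname{tr}\tilde A+O(\|\tilde A\|^2+\|\tilde A\|\|\bar A\|).$$
Let $B=\tilde A'-(d^{-1}\operatorname{tr}\tilde A')I$, which has trace zero. Subtracting the two expansions gives
$$\log(U_0^T\widehat\Omega^{-1}U_0)=\log X-e'-\xi^TB\xi+O(\varepsilon^{1+\iota/2}).$$
Up to $O(\varepsilon^2)$, the rejection probability therefore lies between the two values of $\operatorname{pr}(\log X>\log\chi+N_\pm)$, where
$$N_\pm=(\chi-d)\tau/(2d)+\gamma+e'+\xi^TB\xi\pm C\varepsilon^{1+\iota/2}.$$

Given $\theta$, the vector $U_0$ is Gaussian with mean $\theta$ and, by Lemma 1, covariance $I+O(\rho)$. Replacing this covariance by $I$ changes probabilities by $O(\rho)$. After the replacement, $U_0$ is spherically symmetric. Hence $X$, $\xi$ and $(e',B)$ are independent, $X$ has survival function $G_\delta$, and $\xi$ is uniform.

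In particular, $E(\xi^TB\xi\mid e',B)=\operatorname{tr}B/d=0$. By (A.3) and the variance formula of Lemma 3,
$$EN_\pm=\frac{(\chi-d)\tau}{2d}+\gamma+\beta_f+o(\varepsilon),\qquad EN_\pm^2=\frac{2\tau}d+o(\varepsilon),\qquad E|N_\pm|^3=O(\varepsilon^{3/2}).$$
Lemma 4 completes the proof. $\square$

For $\delta=0$, the proposition gives $E_{0,f}\varphi_{b,0}=\alpha-a_S\beta_f+o(\varepsilon)$. Insert this into (A.1) and use $L_\delta(\chi)a_S=\chi g_\delta(\chi)$. The terms with $\beta_f$ cancel in the power loss, so
$$\Delta_S(\varphi_{b,0})\le a_Sb+o(\varepsilon),\qquad\Delta_P(\varphi_{b,0})=a_P\tau/d+o(\varepsilon).\tag{A.4}$$

#### A.2.2 A lower bound

**Proposition 2.** *Fix $\delta>0$. Let $\varphi$ be a sequence of tests with*
$$\alpha_p=E_{0,I}\varphi\to\alpha,\qquad\Delta=\Pi(\delta,\alpha_p)-E_{\delta,I}\varphi=O(\varepsilon).$$
*Let $\psi$ be a sequence of real even functions with $(1+\psi)I\in\mathcal F$, $\|\psi\|_\infty=O(\varepsilon)$ and*
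$$v=\frac{dp}{4\pi}\int_{-\pi}^\pi\psi^2=O(\varepsilon).$$
*Then $\Delta\ge0$ and, uniformly for $t$ in compact subsets of $(0,\infty)$,*
$$\big|E_{0,(1+\psi)I}\varphi-\alpha_p-a_S\psi(0)\big|\le t\Delta+\frac{a_S^2\,v}{2t\,a_P(\delta)}+o(\varepsilon).$$

*Proof.* Write $E=E_{0,I}$ and $L=L_\delta$. Under this law, the $U_j$ are independent standard normal vectors.

*Distance from the Wald test.* Let $X=|U_0|^2$, $\chi_p=G_0^{-1}(\alpha_p)$ and $\varphi^*=1\{X>\chi_p\}$. The likelihood ratio of the alternative $(\delta,I)$ is $L(X)$. Since $E\varphi^*=E\varphi$ and $L$ is increasing,
$$\Delta=E(\varphi^*-\varphi)L(X)=E\,|\varphi-\varphi^*|\,|L(X)-L(\chi_p)|.\tag{A.5}$$
For every $y>0$, it follows that $E|\varphi-\varphi^*|\le\operatorname{pr}\{|L(X)-L(\chi_p)|\le y\}+\Delta/y$. Hence $E|\varphi-\varphi^*|\to0$.

*The likelihood ratio of the perturbation.* Let $A$ be the $p\times p$ Toeplitz matrix with symbol $\psi$. Then $\|A\|\le\|\psi\|_\infty$ and $(d/2)\operatorname{tr}A^2\le v$. Let $A'$ be the compression of $A$ to the orthogonal complement of $D_0$.

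Denote by $\Lambda$ the likelihood ratio of $(0,(1+\psi)I)$ to $(0,I)$. Put $\Lambda'=E(\Lambda\mid U_1,\dots,U_{p-1})$, which is the likelihood ratio based on these vectors alone. If $a_i$ are the eigenvalues of $A$, then for $n=0,\dots,4$,
$$E\Lambda^n=\prod_i(1+a_i)^{-d(n-1)/2}\{1-(n-1)a_i\}^{-d/2}=1+\frac{n(n-1)}2\cdot\frac d2\operatorname{tr}A^2+O(\varepsilon^2).$$
The same formula holds for $\Lambda'$ with $A'$ in place of $A$. For $\zeta=\Lambda'-1$, the binomial expansion gives
$$E\zeta^2\le v+O(\varepsilon^2),\qquad E\zeta^4=O(\varepsilon^2),\qquad\text{and hence}\qquad E|\zeta|^3=O(\varepsilon^{3/2}).$$
Since $0\le\operatorname{tr}A^2-\operatorname{tr}A'^2\le2\|A\|^2$, we also have
$$E(\Lambda-\Lambda')^2=E\Lambda^2-E\Lambda'^2=O(\varepsilon^2).$$

*Decomposition.* We have
$$E_{0,(1+\psi)I}\varphi-\alpha_p=E\varphi^*(\Lambda-1)+E(\varphi-\varphi^*)(\Lambda-\Lambda')+E(\varphi-\varphi^*)\zeta .$$
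Under $(1+\psi)I$, Lemma 1 shows that $U_0\sim\mathcal N(0,\sigma^2I)$ with $\sigma^2=1+\psi(0)+O(\rho)$. The first term is therefore
$$G_0(\chi_p/\sigma^2)-G_0(\chi_p)=a_S\psi(0)+o(\varepsilon).$$
By the Cauchy–Schwarz inequality, the second term is at most $(E|\varphi-\varphi^*|)^{1/2}O(\varepsilon)=o(\varepsilon)$ in absolute value.

For the third term, let $\varsigma=\operatorname{sign}(\chi_p-X)$, so that $\varphi-\varphi^*=\varsigma|\varphi-\varphi^*|$ almost surely. The variables $\zeta$ and $X$ are independent, and $|\varphi-\varphi^*|\le1$. Thus (A.5) gives
$$\pm E(\varphi-\varphi^*)\zeta-t\Delta\le E\,m(\pm\zeta),\qquad m(y)=E\big\{y\varsigma-t|L(X)-L(\chi_p)|\big\}_+ .$$
The integrand defining $m(y)$ vanishes unless $X$ lies on one side of $\chi_p$, at distance $O(|y|)$. Expanding $L$ and $g_0$ at $\chi_p$ yields
$$m(y)=\frac{g_0(\chi_p)}{2tL'(\chi_p)}\,y^2+O(|y|^3).$$
This holds for all real $y$, because $m(y)\le|y|$. Finally, $g_0(\chi)/L'(\chi)=a_S^2/a_P(\delta)$, and the moment bounds for $\zeta$ give the claim. $\square$

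Now let $b=b_0\varepsilon$, let $\psi$ be the function of Lemma 2(iii), and put $f_\pm=(1\pm\psi)I$. Then $\psi(0)\sim(2q+1)b$ and $v\sim2dq^2b^2/\tau$. Set
$$\Delta^*=a_P(\delta)\tau/d,\qquad t=qa_Sb/\Delta^* .$$
This $t$ converges to a positive constant, and $a_S^2v/\{2ta_P(\delta)\}\sim qa_Sb$. Applying Proposition 2 to $\pm\psi$ gives
$$\pm\big(E_{0,f_\pm}\varphi-\alpha_p\big)\ge a_Sb\,\big(1+q-q\Delta/\Delta^*\big)-o(\varepsilon).\tag{A.6}$$

#### A.2.3 Matching the bounds

Suppose that $\Delta_S(\varphi)\le s\varepsilon$. Then $\alpha_p\to\alpha$. Take $b=s\varepsilon/a_S$ and any $\delta>0$. It suffices to consider subsequences along which $\Delta\le2\Delta^*$, so that (A.6) applies.

Use the plus sign if $\alpha_p\ge\alpha$ and the minus sign otherwise. The left side of (A.6) is then at most $s\varepsilon=a_Sb$. It follows that $\Delta\ge\{1-o(1)\}\Delta^*$. By Lemma 2(i) and $p^{-1}\varepsilon^{-1/q}=\varepsilon$,
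$$\Delta^*\sim d^{-1}\kappa\,a_P(\delta)(a_SM/s)^{1/q}\varepsilon .$$
Choosing $\delta$ to maximize $a_P(\delta)$ proves the lower bound.

For $b=b_0\varepsilon$ with $b_0<s/a_S$, the test $\varphi_{b,0}$ satisfies the constraint for large $p$, by (A.4). Letting $b_0$ increase to $s/a_S$ sufficiently slowly proves the upper bound. $\square$

### A.3 Proof of Theorem 2

Put $c=\chi g_\delta(\chi)$ and $b=b_\delta$. By Lemma 2(i) and the definition of $b_\delta$, we have $\Delta^*\sim qcb$.

Let $\gamma=(1+\eta)b$ with $\eta>0$. By Proposition 1, $\varphi_{b,\gamma}$ has level at most $\alpha$ throughout $\mathcal F$ for large $p$. Its power at white noise is $G_\delta(\chi)-(1+\eta+q)cb+o(\varepsilon)$. Letting $\eta$ decrease to zero slowly proves attainment.

Conversely, let $\varphi$ have level at most $\alpha$ throughout $\mathcal F$. Then
$$G_\delta(\chi)-E_{\delta,I}\varphi=\{\Pi(\delta,\alpha)-\Pi(\delta,\alpha_p)\}+\Delta .$$
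Both terms are nonnegative, the second by the Neyman–Pearson lemma. We may assume that their sum is $O(\varepsilon)$. Then $\alpha-\alpha_p=O(\varepsilon)$ and $\Delta=O(\varepsilon)$.

Since $E_{0,f_+}\varphi\le\alpha$, (A.1) and (A.6) show that the first term is at least
$$cb(1+q-q\Delta/\Delta^*)-o(\varepsilon)=(1+q)cb-\Delta-o(\varepsilon).$$
Adding $\Delta$ completes the proof. $\square$

### A.4 Proof of Theorem 3

Assume $\Omega=1$. Put $b=M/S$ and $k_l=(1-|l|/S)_+$, so that $\tau\sim2S/(3p)$. Let $T=(k_{s-t})_{s,t=1}^p$ and $J=I-D_0D_0^T$, and let $\Sigma$ be the covariance matrix of $Y=(Y_1,\dots,Y_p)^T$. Then $m_1=\operatorname{tr}(JTJ)=p-S+o(S)$. Write
$$\widehat\Omega_{NW}=\frac{m_1}{p}(1+e_{NW}),\qquad e_{NW}=\frac{Y^TJTJY}{m_1}-1 .$$

*Mean.* We have $\|T\|=O(S)$, and $|(\Sigma-I)D_0|=O(\rho^{1/2})$ by Lemma 1(iii). Therefore
$$m_1Ee_{NW}=\operatorname{tr}\{JTJ(\Sigma-I)\}=p\sum_l\{k_l(1-|l|/p)-1\}\Gamma_l+O(S\rho^{1/2}).$$
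The factor in braces is at most $|l|/S+|l|/p$ in absolute value. Hence $|Ee_{NW}|\le b+o(\varepsilon)$.

*Variance.* The product formula for cosines and (B.1) below give
$$\sum_{j=0}^{p-1}K_b(x_j)D_jD_j^T=T+H,\qquad H_{st}=k_{s+t-1}+k_{2p+1-s-t}.$$
Thus the variable $e$ of Proposition 1 equals $Y^TJ(T+H)JY/m_2-1$, where $m_2=\sum_{j\ge1}K_b(x_j)=p+O(S)$. Since $\|H\|_F=O(S)$ and $\|T\|_F^2=O(pS)$, the matrices of the two quadratic forms differ by $O(\varepsilon)$ in Frobenius norm. Lemma 3 now gives
$$\operatorname{var}(e_{NW})=2\tau+o(\varepsilon),\qquad\|e_{NW}\|_{L^n}=O(\varepsilon^{1/2}),\qquad\|e_{NW}-e_{NW}'\|_{L^n}=O(\varepsilon^{1+\iota}).$$

*Rejection probability.* Outside an event of probability $O(\varepsilon^2)$, the test rejects when $\log U_0^2>\log\chi+N$, where
$$N=(\chi+1)\tau/2+e_{NW}'-e_{NW}'^{\,2}/2+o(\varepsilon)$$
and the remainder has a deterministic bound. The leading terms have mean $(\chi-1)\tau/2+Ee_{NW}+o(\varepsilon)$, second moment $2\tau+o(\varepsilon)$ and third absolute moment $o(\varepsilon)$.

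As in Proposition 1, we may replace $\operatorname{var}(U_0)$ by one and apply Lemma 4. This gives (A.4) for $\varphi_{NW}$. The size distortion cannot be asymptotically smaller than $a_Sb$ along any subsequence, since that would contradict the lower bound in Theorem 1. $\square$

## Appendix B: Proofs of Auxiliary Lemmas

The first lemma solves the bias–variance problem in the regression and supplies the least favourable perturbation.

**Lemma 2.** *Let $c\varepsilon\le b\le\varepsilon^{3/4}$ for a constant $c>0$. Then:*

*(i) $\tau\sim\kappa(M/b)^{1/q}/p$ and $\sum_jw_j^2x_j^{2r}=o(\tau)$;*

*(ii) $\|\sum_jw_j\operatorname{var}(U_j)-I\|\le\{1+o(1)\}b$, uniformly over $f\in\mathcal F$ with $\Omega=I$;*

*(iii) there is a positive multiple $\psi$ of $K_b$ such that $(1\pm\psi)I\in\mathcal F$ and*
$$\|\psi\|_\infty=\psi(0)\sim(2q+1)b,\qquad\frac p{2\pi}\int_{-\pi}^\pi\psi^2\sim\frac{4q^2b^2}{\tau}.$$

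*Proof.* With $c_q=q/(q+1)$, we use
$$\int_0^1(1-y^q)\,dy=c_q,\qquad\int_0^1y^q(1-y^q)\,dy=\frac{c_q}{2q+1},\qquad\int_0^1(1-y^q)^2dy=\frac{2qc_q}{2q+1}.$$

*Case $\mathcal S_q(M)$.* Here $K_b(x)=(1-|x/h|^q)_+$, with $Mh^q=(2q+1)b$. Thus $h\to0$ and $ph\to\infty$. Riemann sums give
$$\tau\sim\frac{2\pi(q+1)}{(2q+1)ph},\qquad M\sum_jw_jx_j^q\sim b .$$
The weights are nonnegative and vanish for $x_j>h$. This proves (i) and, with Lemma 1(ii), also (ii).

Let $\psi=\eta K_b$, where $\eta/(1-\eta)=Mh^q$. Then
$$\frac{|\psi(x)-\psi(0)|}{1\pm\eta}\le M|x|^q,$$
so $(1\pm\psi)I\in\mathcal F$. Moreover, $\int\psi^2=4qc_qh\eta^2/(2q+1)$, which gives (iii).

*Case $\mathcal C_q(M)$.* Put $S=(M/b)^{1/q}$ and $k_l=(1-|l/S|^q)_+$. Then $S\to\infty$ and $S=O(p\varepsilon)$. The window $K_b$ is a convex combination of Dirichlet kernels, so
$$|K_b(x)|\le C\min\{S,1/|x|\}.$$

Let $\sum''$ denote a sum over $j=0,\dots,p$ in which the two end terms have weight $1/2$. Let $k^{\rm per}$ be the $2p$-periodic extension of $k$. Discrete orthogonality gives
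$$p^{-1}\sum{}''K_b(x_j)\cos(lx_j)=k_l^{\rm per}\qquad(l\in\mathbb Z).\tag{B.1}$$
Removing the end terms, we obtain
$$p^{-1}\sum_{j=1}^{p-1}K_b(x_j)=1+O(S/p),\qquad p^{-1}\sum_{j=1}^{p-1}K_b(x_j)^2=\sum_lk_l^2+O(S^2/p)\sim\kappa S .$$
Hence $\tau\sim\kappa S/p$. The frequencies $x_j>S^{-1/2}$ contribute only $O(S^{1/2}/p)=o(\tau)$ to $\tau$. This proves (i).

Next, $\sum_j|w_j|=O(\log p)$. By Lemma 1(i), replacing $\operatorname{var}(U_j)$ by $\operatorname{Re}f(x_j)$ in (ii) costs $O(\rho\log p)=o(b)$. By (B.1) and $\sum_l\Gamma_l=I$,
$$p^{-1}\sum{}''K_b(x_j)\{\operatorname{Re}f(x_j)-I\}=\sum_l(k_l^{\rm per}-1)\Gamma_l .$$
Since $|k_l^{\rm per}-1|\le|l/S|^q$, the right side has norm at most $MS^{-q}=b$. On the left, the term $j=0$ vanishes and the term $j=p$ is $O(1/p)$. This proves (ii).

Finally, let $\psi=\eta K_b$ with
$$\eta=\frac{M}{\sum_l|l|^qk_l+MK_b(0)} .$$
Then $\|\psi\|_\infty=\psi(0)<1$ and $\eta\sum_l|l|^qk_l=M\{1-\psi(0)\}$. Hence $(1\pm\psi)I\in\mathcal F$. We have
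$$K_b(0)\sim2c_qS,\qquad\sum_l|l|^qk_l\sim\frac{2c_qS^{q+1}}{2q+1},\qquad\frac1{2\pi}\int K_b^2\sim\kappa S,$$
and these give (iii). $\square$

The next lemma separates the variance estimators from the sample mean.

**Lemma 3.** *Let $f\in\mathcal F$ with $\Omega=I$. There are Gaussian vectors $U_1',\dots,U_{p-1}'$, jointly independent of $U_0$, with the following property. For a symmetric matrix $Q$, put $\Omega_Q=\sum_{i,j\ge1}Q_{ij}U_iU_j^T$, and define $\Omega_Q'$ from the $U_j'$ in the same way. Then, for every $n$,*
$$\|\Omega_Q-E\Omega_Q\|_{L^n}\le C\|Q\|_F,\qquad\|\Omega_Q-\Omega_Q'\|_{L^n}\le C\|Q\|_F\,\rho^{1/2}.$$
*If $Q=\operatorname{diag}(w_j)$ with the weights of Lemma 2, then $\operatorname{var}(\operatorname{tr}\Omega_Q/d)\sim2\tau/d$.*

*Proof.* The joint covariance matrix of $U_1,\dots,U_{p-1}$ has norm at most $\sup_x\|f(x)\|\le C$. Each entry of $\Omega_Q$ is therefore a Gaussian quadratic form with variance at most $C\|Q\|_F^2$. All $L^n$ norms of such forms are equivalent (Janson, 1997, Chapter 5). This proves the first bound.

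Let $V=U_0-\theta$, $B_j=R_{j0}\operatorname{var}(V)^{-1}$ and $U_j'=U_j-B_jV$. The $U_j'$ are jointly independent of $(V,\theta)$, and their joint covariance is dominated by that of the $U_j$. By Lemma 1, $\sum_{j\ge1}\|B_j\|_F^2=O(\rho)$. Now
$$\Omega_Q-\Omega_Q'=\sum_{i,j}Q_{ij}\big(U_i'V^TB_j^T+B_iVU_j'^T\big)+\sum_{i,j}Q_{ij}B_iVV^TB_j^T .$$
Given $V$, the entries of the first sum are centred Gaussian with variance at most $C\|Q\|^2\rho|V|^2$. The entries of the second sum are at most $C\|Q\|\rho|V|^2$ in absolute value. This proves the second bound.

For diagonal $Q$,
$$\operatorname{var}(\operatorname{tr}\Omega_Q)=2\sum_{i,j}w_iw_j\|\operatorname{cov}(U_i,U_j)\|_F^2=2d\tau+4\sum_jw_j^2\operatorname{tr}R_{jj}+2\sum_{i,j}w_iw_j\|R_{ij}\|_F^2 .$$
By Lemmas 1(iii) and 2(i), $\sum_jw_j^2\sum_i\|R_{ij}\|_F^2=o(\tau)$. The last term is $o(\tau)$ because $2|w_iw_j|\le w_i^2+w_j^2$. The middle term is $o(\tau)$ by the Cauchy–Schwarz inequality. $\square$

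The last lemma converts bias and variance on the log scale into size and power.

**Lemma 4.** *Let $X$ have survival function $G_\delta$, and let $N$ be independent of $X$. Suppose that $\tau$ and $\beta$ are $O(\varepsilon)$ and that*
$$EN=\frac{(\chi-d)\tau}{2d}+\beta+o(\varepsilon),\qquad EN^2=\frac{2\tau}d+o(\varepsilon),\qquad E|N|^3=o(\varepsilon).$$
*Then, uniformly in $\delta\ge0$,*
$$\operatorname{pr}(\log X>\log\chi+N)=G_\delta(\chi)-\chi g_\delta(\chi)\beta-a_P(\delta)\tau/d+o(\varepsilon).$$

*Proof.* Put $F(y)=G_\delta(\chi e^y)$. Using $g_\delta=L_\delta g_0$ and $\{xg_0(x)\}'=(d-x)g_0(x)/2$, we find
$$F'(0)=-\chi g_\delta(\chi),\qquad F''(0)=-a_P(\delta)+\chi g_\delta(\chi)(\chi-d)/2 .$$
The first three derivatives of $F$ are bounded on $[-1,1]$ uniformly in $\delta$, and $0\le F\le1$. Hence
$$|F(y)-F(0)-F'(0)y-F''(0)y^2/2|\le C|y|^3\qquad\text{for all }y\in\mathbb R .$$
Substitute $y=N$ and take expectations. The two terms containing $\chi-d$ cancel, which gives the claim. $\square$
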